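\documentclass[10pt,prd,onecolumn,aps,amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\hd}[1]{\bigskip\noindent{\bf #1}\medskip}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1}\smallskip}
\begin{document}
\title{Fractional Moments and the Kardar-Parisi-Zhang Equation with Coloured Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For the KPZ equation with noise spectrum $k^{-2\rho}$ in $D$ dimensions, field theory predicts $z=(D+4-2\rho)/3$. We prove this in every dimension, for an interval of $\rho$ below $D/2$, at any coupling and with short-range noise of any strength added. The height correlations, the upper tail and the polymer displacement are determined up to constant factors. The predicted lower bound on the width is proved whenever $0<D-2\rho<2$.
\end{abstract}
\maketitle

Nearly four decades ago, Medina, Hwa, Kardar and Zhang [1] studied the KPZ equation [2] with spatially coloured noise. In suitable units it reads
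\[
\partial_t h=\tfrac12\nabla^2h+\tfrac12(\nabla h)^2+\eta,\qquad h(x,0)=0,\qquad
\E\,\eta(x,t)\eta(x',t')=R(x-x')\delta(t-t'),\tag{1}
\]
with $x\in\mathbb R^D$ and $R(x)=\int e^{ik\cdot x}\hat R(dk)$. For a spectrum $|k|^{-2\rho}$ the correlations decay as $|x|^{-\theta}$, where $\theta=D-2\rho$. When this tail dominates, their one-loop calculation gives
\[
z=\frac{4+\theta}{3},\qquad \alpha=\frac{2-\theta}{3},\qquad \beta=\frac{\alpha}{z}=\frac{2-\theta}{4+\theta}.\tag{2}
\]
Bhattacharjee and Gangopadhyay [3] recovered this $z$ by stochastic quantisation, again at one loop. Janssen, T\"auber and Frey [4] argued that it holds to all orders wherever the long-range fixed point is stable. That stability is a strong-coupling question, which has been treated by truncated flow equations [5]. Other arguments give other exponents [6,7].

The rigorous results leave a gap. Lacoin [8] showed that the wandering exponent of the associated polymer lies between $3/(4+\theta)$ and $3/4$, and that $\Var\,h\ge c\,t^{1-3\theta/4-\epsilon}$. The exponents are known for white noise in $D=1$ [9]. They are also known for a discrete ground-state model with fractional Brownian disorder, which corresponds to $\theta<0$ [10]. The polymer has been analysed in the limit $D\to\infty$ [11]. We know of no proof of (2) for any $\theta>0$ in finite dimension. The difficulty is that $\beta<1/2$, so the short wavelengths must be shown to fluctuate less than a sum over time of independent terms would. In this work we give such a proof.

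We take $R\ge0$ and $\int\hat R(dk)/(1+k^2)<\infty$. Then $h=\log Z$, where $Z$ is the It\^o solution of $\partial_tZ=\frac12\nabla^2Z+\eta Z$ with $Z(x,0)=1$ [12]. We use two conditions, with constants $A,a>0$:
\[
\text{(U)}\quad R(x)\le A|x|^{-\theta}\ \text{ for }|x|\ge2,\qquad\qquad
\text{(L)}\quad \hat R(dk)\ge a|k|^{\theta-D}dk\ \text{ for }|k|\le a .
\]
For $0<\theta<\min(2,D)$ the pure spectrum $|k|^{-2\rho}$ satisfies both, at any amplitude. It still does after we add a bounded nonnegative short-range covariance or, in $D=1$, white noise. Put
\[
\gamma=\lim_{t\to\infty}\frac{\E h(0,t)}{t},\qquad
\psi(n)=\lim_{t\to\infty}\frac{1}{nt}\log\E e^{nh(0,t)}-\gamma .
\]
Let $\ell(t)^2$ be the mean square end-to-end displacement of the polymer of length $t$, and write $\|X\|_p=(\E|X|^p)^{1/p}$.

\medskip\noindent{\bf Theorem.} {\it Let $z,\alpha,\beta$ be given by (2).

{\rm(A)} If {\rm(L)} holds with $0<\theta<2$, then $\Var\,h(x,t)\ge c\,t^{2\beta}$ for $t\ge1$.

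{\rm(B)} There is $\theta_0\in(0,1/2]$, depending only on $D$, such that {\rm(U)} with $0<\theta\le\theta_0$ implies
\[
\|h(x,t)-\gamma t\|_p\le C_p\,t^\beta,\qquad \|h(x,t)-h(0,t)\|_p\le C_p|x|^\alpha\tag{3}
\]
for all $p<\infty$, $t\ge1$ and $|x|\ge1$.

{\rm(C)} If {\rm(U)} and {\rm(L)} hold with $0<\theta\le\theta_0$, then for $t\ge2$, $|x|\ge1$, $0<n\le1$ and $1\le u\le c\,t^{1-\beta}$,
\[
\Var\,h(x,t)\asymp t^{2\beta},\qquad
\E[h(x,t)-h(0,t)]^2\asymp\min(|x|^{2\alpha},t^{2\beta}),\qquad \ell(t)\asymp t^{1/z},\tag{4a}
\]
\[
\psi(n)\asymp n^{1/\beta-1},\qquad
-\log\mathbb P\big(h(x,t)-\gamma t\ge u\,t^\beta\big)\asymp u^{1/(1-\beta)} .\tag{4b}
\]}

Here $\asymp$ means that the ratio of the two sides lies between positive constants. Constants $c,C$ may depend on the noise, while $C_D$ depends only on $D$. All may change from line to line. The number $\theta_0$ given by the proof is small, and we do not evaluate it.

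\hd{1. Directed Polymers and Fractional Moments}

We first recall three tools. Until Section 5(d) the covariance $R$ is smooth, but no constant will depend on $R(0)$. For a path $B$, let
\[
H_{s,t}(B)=\int_s^t\eta(B_r,r)\,dr-\tfrac12R(0)(t-s).
\]
Let $W_{s,t}(y,x)$ be the average of $e^{H_{s,t}}$ over Brownian bridges from $(y,s)$ to $(x,t)$. Then $\E W=1$, and with $p_s$ the heat kernel,
\[
Z(x,t)=\int Z(y,t-s)\,p_s(x-y)\,W_{t-s,t}(y,x)\,dy .\tag{5}
\]
Fix $q\ge1$ such that $\E W_{0,t}(0,0)^2\le e^{2q}$ for $t\le1$. Our constants depend on the noise only through $A,a,\theta,q$.

\sub{(a) Galilean invariance}

For any deterministic continuous path $w$, the sheared noise $\eta(x+w_t,t)$ has the same law as $\eta$. This is the statistical tilt symmetry [13]. A superscript $w$ marks quantities computed in the sheared noise. In particular, the law of $W_{s,t}(y,x)$ depends only on $t-s$.

\sub{(b) Gaussian convexity}

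For a random variable $X$, put $f_X(n)=n^{-1}\log\E e^{nX}$ and $f_X(0)=\E X$. This function is nondecreasing, and $f_X'(0)=\frac12\Var X$. Chen [14, Theorem 1] proved the following. If $X$ is a convex function of a finite-dimensional Gaussian vector, and $\E e^{nX}<\infty$ for all $n>0$, then $f_X$ is convex on $\mathbb R$. The case $n>0$ goes back to [15], and applications to polymers appear in [16].

The theorem applies to $X=\log\int e^{H(B)}\nu(dB)$ for any finite nonzero measure $\nu$ on paths. Indeed, condition $e^X$ on the first $N$ Gaussian coordinates of the noise. The result has a convex logarithm, converges as $N\to\infty$, and has moments of every real order bounded uniformly in $N$. For such $X$, shifted by any constant,
\[
f_X(1/b)\le b\ \text{ and }\ \E X\ge-b\quad\Longrightarrow\quad\|X\|_p\le C_p\,b .\tag{6}
\]
This is because $f_X(-1/b)\ge2f_X(0)-f_X(1/b)\ge-3b$, so that $\E e^{|X|/b}\le e+e^3$.

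\sub{(c) Superadditivity}

Let $0\le n\le1$. By (5) and Jensen's inequality, $f_{h(0,t)}(n)$ is superadditive in $t$. Hence $\gamma$ and $\psi$ exist, and the limits are suprema. The function $\psi$ is convex and lower semicontinuous on $[0,1]$, hence continuous. It is nonnegative, with $\psi(0)=0$ and $\psi(1)=-\gamma$. Define
\[
F_t=\log W_{0,t}(0,0)-\gamma t,\qquad f_t=f_{F_t},\qquad \Delta(t)=-\E F_t .
\]
Jensen's inequality and (a) show that $\Delta$ is subadditive and that
\[
f_t(n)\le f_{h(0,t)-\gamma t}(n)\le t\,\psi(n),\qquad 0\le n\le1.\tag{7}
\]
So $\Delta\ge0$. Convexity at $n=0,1,2$ gives $\E\log W_{0,t}(0,0)\ge-q$ for $t\le1$. Therefore
\[
-q\le\gamma\le0,\qquad \psi(n)\le qn,\qquad \Delta(t)\le q(1+t).\tag{8}
\]

\hd{2. The Edwards-Wilkinson Term}

The lower bounds come from the part of $h$ that is linear in the noise, as in [8,17]. Let
\[
\mu_s(dy)=Z(y,t-s)\,p_s(y)\,W_{t-s,t}(y,0)\,dy\,/\,Z(0,t)
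\]
be the law at time $t-s$ of the polymer that ends at $(0,t)$. Thus $\ell(t)^2=\E\int y^2\mu_t(dy)$. By Gaussian integration by parts, the orthogonal projection of $h(x,t)$ onto linear functionals of $\eta$ is
\[
\int_0^tds\int\eta(x+y,t-s)\,\E\mu_s(dy).\tag{9}
\]
This is the solution of the linear Edwards-Wilkinson model, with $p_s$ replaced by the exact response function $\E\mu_s$. Put $\chi_s(k)=\E\int e^{ik\cdot y}\mu_s(dy)$. Then
\[
\Sigma^2:=\Var\,h(0,t)\ge\int_0^tds\int|\chi_s(k)|^2\,\hat R(dk).\tag{10}
\]

To bound the spread of $\mu_s$, let $w$ equal $v$ up to time $t-s$ and then fall linearly to $0$ at time $t$. The Cameron-Martin formula gives
\[
h^w(0,t)-h(0,t)=\log\int e^{v\cdot y/s-v^2/2s}\,\mu_s(dy).\tag{11}
\]
The left side has $L^1$ norm at most $2\Sigma$. Using both $v$ and $-v$, and Jensen's inequality, we get
\[
s^{-1}\,\E\int|v\cdot y|\,\mu_s(dy)\le\log2+v^2/2s+4\Sigma .
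\]
Take $v$ along each axis in turn, with $v^2=s(1+\Sigma)$. This gives $\E\int|y|\mu_s(dy)\le5D\sqrt{s(1+\Sigma)}$. So $|\chi_s(k)|\ge1/2$ for $s\le t$ and $|k|\le c[t(1+\Sigma)]^{-1/2}$. For $t\ge1$, (10) and (L) now yield
\[
\Sigma^2\ge c\,t^{1-\theta/2}(1+\Sigma)^{-\theta/2}.
\]
If $\Sigma\ge1$, this says $\Sigma\ge c\,t^\beta$. If $\Sigma<1$, it says $\Sigma^2\ge c\,t^{1-\theta/2}\ge c\,t^{2\beta}$. This proves (A).

\hd{3. Three Inequalities for the Moments}

This section uses neither (U) nor (L).

\sub{(a) Coarse graining}

Let $T=t+2s$, and let $\pi_0(x,y)=p_s(x)p_t(y-x)p_s(y)/p_T(0)$. This is the density of $(B_s,B_{s+t})$ for the bridge from $(0,0)$ to $(0,T)$. Put
\[
V_{s,t}=\iint\pi_0(x,y)\,W_{s,s+t}(x,y)\,dx\,dy .
\]
Then $W_{0,T}(0,0)/V_{s,t}$ is an average of $W_{0,s}(0,x)W_{s+t,T}(y,0)$, with weights determined by the noise in $[s,s+t]$. By Jensen's inequality, the conditional mean of $F_T$ given that noise is at least $\log V_{s,t}-\gamma t-2\Delta(s)$. Hence, for $n\ge0$,
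\[
f_{\log V_{s,t}-\gamma t}(n)\le f_T(n)+2\Delta(s).\tag{12}
\]

We claim a converse to (7). For $0<n\le1$, $s\ge2$ and $T\ge3s$,
\[
f_T(n)\ge(T-2s)\psi(n)-2\Delta(s)-\frac{C_D}{n}\log\frac Ts-C_D\log s-q .\tag{13}
\]
The proof adapts the fractional-moment coarse graining of [18]. Read time backwards from the endpoint of $Z(0,N(t+1))$, and cut it into $N$ blocks. Each block consists of a unit layer followed by a slab of length $t$. Averaging over the noise in the unit layers can only increase the $n$th moment. It replaces $Z$ by
\[
\hat Z=\int\prod_{j=1}^Np_1(y_{j-1}-x_j)\,p_t(x_j-y_j)\,W^{(j)}(x_j,y_j)\,dx_j\,dy_j,\qquad y_0=0,
\]
where the $W^{(j)}$ are independent copies of $W_{0,t}$.

Let $g(x)=e^{-x^2/2s}$, and let $w$ run over the lattice $(s/n)^{1/2}\mathbb Z^D$. Keeping only the lattice point nearest to $y$ shows that
\[
p_1(y-x)\le e^{D/n}\sum_wg(y-w)g(x-w),\qquad 1\le e^{D/n}\sum_wg(y-w).
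\]
Also $p_1(x_1)\le g(x_1)$. Therefore $\hat Z\le e^{ND/n}\sum_{w_1,\dots,w_N}\prod_jU_j(w_{j-1},w_j)$, where $w_0=0$ and
\[
U_j(w,w')=\iint g(x-w)\,p_t(x-y)\,W^{(j)}(x,y)\,g(y-w')\,dx\,dy .
\]
By Galilean invariance, $U_j(w,w')$ has the law of $(2\pi s)^Dp_T(w-w')V_{s,t}$. Use $(\sum b_i)^n\le\sum b_i^n$ and independence, take $N$th roots, and let $N\to\infty$. The result is
\[
e^{n(t+1)(\gamma+\psi(n))}\le e^D(2\pi s)^{nD/2}\,\E V_{s,t}^n\sum_we^{-nw^2/2T}.
\]
The sum is at most $(1+\sqrt{2\pi T/s})^D$. Together with (12) and (8), this gives (13).

\sub{(b) Confinement to a tube}

Define $F_T^r$ like $F_T$, but keep only paths with $\max|B|\le r$. For $0<n\le1$ and a suitable $C_D\ge1$,
\[
f_{F_T^r}(n)\ge f_T(n)-\frac{\log2}{n}\qquad\text{when }r=C_D\sqrt{T/n}.\tag{14}
\]
To see this, write $W=W_{0,T}(0,0)$ and let $\langle\cdot\rangle$ be the corresponding polymer average. Define a probability law on paths by $P_n(\cdot)=\E[W^n\langle\cdot\rangle]/\E W^n$. For a shear $w$ vanishing at times $0$ and $T$,
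\[
W^w=W\Big\langle\exp\Big(\int\dot w\cdot dB-\tfrac12\int\dot w^2\Big)\Big\rangle .
\]
Now $\E(W^w)^n=\E W^n$, and $\langle G\rangle^n\ge\langle G^n\rangle$ for $G\ge0$. Hence
\[
P_n\Big(\exp n\!\int\dot w\cdot dB\Big)\le\exp\Big(\frac n2\int\dot w^2\Big).
\]
The choice $\dot w=(\lambda/n)\big(\mathbf 1_{[t_1,t_2]}-(t_2-t_1)/T\big)$ gives
\[
P_n\big(e^{\lambda\cdot(B_{t_2}-B_{t_1})}\big)\le e^{\lambda^2(t_2-t_1)/2n}.
\]
So the increments are sub-Gaussian, with diffusion constant $1/n$. Dudley's chaining bound and Markov's inequality give $P_n(\max|B|\le r)\ge1/2$. If $I$ is the indicator of this event, then
\[
\E[W^n\langle I\rangle^n]\ge\E[W^n\langle I\rangle]\ge\tfrac12\E W^n,
\]
which is (14).

\sub{(c) A choice between two routes}

Put $F_T(v)=\log W_{0,T}(v,v)-\gamma T$. For all $s,T>0$ and all $v$,
\[
\E\max\{F_T(v),F_T(-v)\}\le2\Delta(s)+v^2/s+\log2 .\tag{15}
\]
Take the bridge from $(0,0)$ to $(0,T+2s)$, and let $(x,y)$ be its positions at times $s$ and $s+T$. For $\sigma=\pm1$, shift the bridge by the trapezoid that equals $\sigma v$ on $[s,s+T]$ and is linear on the two end intervals. The Cameron-Martin formula writes $W_{0,T+2s}(0,0)$ as the average over $(x,y)$ of
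\[
\frac12\sum_{\sigma=\pm1}e^{-\sigma v\cdot(x+y)/s-v^2/s}\;W_{0,s}(0,x+\sigma v)\,W_{s,s+T}(x+\sigma v,y+\sigma v)\,W_{s+T,T+2s}(y+\sigma v,0).
\]
For each $(x,y)$, keep only the sign $\sigma^*$ with the larger middle factor. Apply Jensen's inequality to the average over $(x,y)$, and then take $\E$. The two outer factors are independent of $\sigma^*$, so each contributes $\gamma s-\Delta(s)$. By Galilean invariance, the joint law of the two middle factors does not depend on $(x,y)$. So neither does $\E\sigma^*$, and the term $\sigma^*v\cdot(x+y)/s$ averages to zero. We obtain
\[
\E F_{T+2s}\ge\E\max\{F_T(v),F_T(-v)\}-2\Delta(s)-v^2/s-\log2 .
\]
Since $\E F_{T+2s}\le0$, (15) follows.

\hd{4. The Growth Exponent}

From now on (U) holds with $0<\theta\le1/2$. Put $\delta=1/\beta-2=3\theta/(2-\theta)$. Then $0<\delta\le1$ and $1/3\le\beta<1/2$.

\sub{(a) From the moments to the mean}

Suppose that $\psi(m)\le Km^{1+\delta}$ for $n\le m\le1$, where $K^{1/3}\ge(1+2^{10})q$. We show that
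\[
\Delta(t)\le C_D(Kt)^\beta\qquad\text{for }1\le t\le1/(Kn^{1/\beta}).\tag{16}
\]
Bounding the bias of a mean by the size of the fluctuations is an idea of Alexander [19]. Here convexity does it without a logarithmic loss.

For $t\le2^{10}$, (16) follows from (8). For larger $t$, take $m=(Kt)^{-\beta}$, which lies in $[n,1]$. Convexity gives $\Delta(t)\le f_t(m)-2f_t(m/2)$. By (7), the first term is at most $Ktm^{1+\delta}=(Kt)^\beta$. Apply (13) with $s=2^{-9}t$ to the second. This gives
\[
\Delta(t)\le4\Delta(2^{-9}t)+C_D(Kt)^\beta .
\]
Since $4\cdot2^{-9\beta}\le1/2$, iteration proves (16).

\sub{(b) The bound on the moments}

We now prove the central estimate. There is $\delta_0=\delta_0(D)\in(0,1]$ such that for $\delta\le\delta_0$, and some $K=K(D,A,q)$,
\[
\psi(n)\le Kn^{1+\delta}\qquad\text{for }0\le n\le1 .\tag{17}
\]
The number $\theta_0$ is then defined by $\delta_0=3\theta_0/(2-\theta_0)$.

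The idea is as follows. At the first scale where (17) fails, $\psi$ is nearly linear over a wide range. This makes the free energy nearly a centred Gaussian, even inside a thin tube. Choosing the better of two such tubes would then beat the growth rate $\gamma$. Induction on scales against a power-law bound was used for first-passage percolation in [20,21]. The gain there comes from chaos or from a logarithmic Sobolev inequality, and here it comes from (13)--(15).

Let $M$ be a large number, to be fixed in terms of $D$ alone. Choose $\delta_0\in(0,1]$ so that
\[
(2M)^{1+\delta_0}\le2M+M^{-1/2}.
\]
Let $K$ be large in terms of $M,D,A,q$, and suppose that (17) fails. Since $\psi(1)\le q<K$, there is a largest $n\in(0,1)$ with $\psi(n)=Kn^{1+\delta}$. For $m\in[n,1]$ we then have $\psi(m)\le Km^{1+\delta}$. Put
\[
T=\frac1{n\psi(n)}=\frac{1}{Kn^{1/\beta}},\qquad r=C_D\sqrt{\frac{T}{Mn}},\qquad X=nF_T^r,
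\]
with $C_D$ as in (14). By (8), $n\le q/K$ and $T\ge1/(qn^2)$. We may therefore assume $2Mn\le1$, $T\ge2M^{3/2}$ and $r\ge1$. Because $n(Ks)^\beta=(s/T)^\beta$, (16) gives
\[
n\,[\Delta(s)+\log s+q]\le C_D(s/T)^{1/3}\qquad\text{for }1\le s\le T.\tag{18}
\]

{\it Step 1: $X$ is nearly Gaussian.} By (7), $f_X(u)\le\psi(un)/\psi(n)$. This is at most $u$ for $0\le u\le1$, by convexity of $\psi$. It is at most $u^{1+\delta}$ for $1\le u\le2M$, by the choice of $n$. So
\[
f_X(u)-u\le M^{-1/2}\qquad\text{on }[0,2M].
\]
In the other direction, convexity gives $\psi(Mn)\ge M\psi(n)$. Apply (13) and (14) at the index $Mn$, with $s=TM^{-3/2}$, and use (18):
\[
f_X(M)\ge(1-2M^{-3/2})M-C_DM^{-1/2}-C_DM^{-1}\log M\ge M-C_DM^{-1/2}.
\]
The function $j(u)=f_X(u)-u$ is convex, so $j(u)\ge2j(M)-j(2M-u)$. Hence
\[
|f_X(u)-u|\le C_DM^{-1/2}\qquad\text{for }0\le u\le2M.\tag{19}
\]
For large $M$ this gives
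\[
\E X\ge-C_DM^{-1/2},\qquad \Var\,e^X\ge40,\qquad \E e^{2X}\le60,\qquad \E e^{4X}\le e^{17}.
\]

{\it Step 2: two tubes are nearly uncorrelated.} Let $X_\pm$ be the copies of $X$ obtained by translating the tube and its endpoints by $\pm v$, where $|v|=2r$. Paths in different tubes stay at least $2r$ apart. We use the Gaussian covariance formula
\[
\mathrm{Cov}(G_1,G_2)=\int_0^1\E\big(\nabla G_1(\eta),\nabla G_2(u\eta+\sqrt{1-u^2}\,\eta')\big)\,du,
\]
where $\eta'$ is an independent copy of $\eta$ and $\nabla$ is the gradient in the Gaussian coordinates. Take $G_1=e^{X_+}$ and $G_2=e^{X_-}$. The inner product is then $n^2G_1G_2$ times an average of $\int_0^TR(B_t-B_t')\,dt$, with one path in each tube. By (U) and the Cauchy-Schwarz inequality,
\[
\mathrm{Cov}(e^{X_+},e^{X_-})\le60A\,n^2T\,r^{-\theta}\le60A\,M^{\theta/2}\,n^{2+\theta/2}\,T^{1-\theta/2}=60A\,M^{\theta/2}K^{\theta/2-1}.
\]
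The powers of $n$ cancel precisely because $\beta=(2-\theta)/(4+\theta)$. This is the point where the exponent is selected.

For large $K$ the covariance is at most $20$, so $\E(e^{X_+}-e^{X_-})^2\ge40$. We also have
\[
(e^{X_+}-e^{X_-})^2\le e^{2\max(X_+,X_-)}\,|X_+-X_-|^{1/2}.
\]
By the Cauchy-Schwarz inequality, $\E|X_+-X_-|\ge2c_0$ with $c_0=400\,e^{-17}$. Hence
\[
\E\max(X_+,X_-)=\E X+\tfrac12\E|X_+-X_-|\ge c_0-C_DM^{-1/2}.
\]

{\it Step 3: contradiction.} We have $X_\pm\le nF_T(\pm v)$. Apply (15) with $s=TM^{-1/2}$. Then $nv^2/s\le C_DM^{-1/2}$, and (18) bounds the other two terms. So
\[
\E\max(X_+,X_-)\le C_DM^{-1/6}.
\]
Steps 2 and 3 give $c_0\le C_DM^{-1/6}$. This is false once $M$ is large in terms of $D$, and (17) is proved.

\medskip
By (16), we now have $\Delta(t)\le Ct^\beta$ for all $t\ge1$. By (7) and (17) at $n=t^{-\beta}$, both $F_t$ and $h(0,t)-\gamma t$ satisfy (6) with $b=Ct^\beta$. This proves the first bound in (3).

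\hd{5. Height Correlations}

We write $O(b)$ for a random variable whose $L^p$ norm is at most $C_pb$ for every $p<\infty$.

\sub{(a) One slab with arbitrary endpoints}

Let $S\ge1$ and $0\le s\le S$. Let $\pi$ be a finite nonzero measure on pairs $\zeta=(y,x)\in\mathbb R^{2D}$, and put $J=\int e^{\zeta^2/S}\pi(d\zeta)$. Then, with constants independent of $\pi$,
\[
\log\pi(\mathbb R^{2D})-O(S^\beta)\le\log\int W_{0,s}(\zeta)\,\pi(d\zeta)-\gamma s\le\log J+O(S^\beta).\tag{20}
\]
The lower bound follows from the inequalities of Jensen and Minkowski, since $F_s=O(S^\beta)$. For $s<4$ the upper bound follows from $\E W=1$ and Markov's inequality.

Let $s\ge4$, and average over the noise in the first and last unit of time. Given $\zeta$, the pair $\zeta'=(B_1,B_{s-1})$ is Gaussian. Its mean has norm at most $|\zeta|$, and its covariance has eigenvalues in $[1/2,1]$. So its density is at most $Ce^{\zeta^2/S}e^{-\zeta'^2/2S}$. The averaged value of $\int W_{0,s}\,d\pi$ is therefore at most $CJ\mathcal I$, where
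\[
\mathcal I=\int e^{-\zeta^2/2S}\,W_{1,s-1}(\zeta)\,d\zeta .
\]
Put $n=s^{-\beta}$, and tile $\mathbb R^{2D}$ by cubes of side $(s/n)^{1/2}$ centred at lattice points $w$. Let $\pi_0$ be the density that defines $V_{s,s-2}$. On the cube centred at $w$,
\[
e^{-\zeta^2/2S}\le Cs^De^{C/n}\,e^{-w^2/4S}\,\pi_0(\zeta-w).
\]
By Galilean invariance, $\int\pi_0(\zeta-w)W_{1,s-1}(\zeta)\,d\zeta$ has the law of $V_{s,s-2}$. Also $\sum_we^{-nw^2/4S}\le(CS/s)^D$. Using $(\sum b_i)^n\le\sum b_i^n$, and then (12), (7), (16) and (17), we find
\[
f_{\log\mathcal I-\gamma s}(n)\le Cs^\beta\,[1+\log(S/s)]\le CS^\beta .
\]
Averaging over part of the noise can only increase an $n$th moment, and $n\ge S^{-\beta}$. So the middle member of (20), minus $\log J$, has an exponential upper tail on the scale $S^\beta$. This proves (20).

Since the constants are uniform, (20) also applies when $\pi$ is random and independent of the noise in the slab.

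\sub{(b) Upper bounds}

Put
\[
\Phi_t(\sigma)=\log\int e^{-y^2/2\sigma}Z(y,t)\,dy,\qquad \Gamma_t(\sigma)=\Phi_t(2\sigma)-\Phi_t(\sigma)\ge0 .
\]
We show that, uniformly in $t\ge0$ and $\sigma\ge1$,
\[
\Gamma_t(\sigma)=O(\sigma^\beta).\tag{21}
\]
Let $N=143$ and $s=\min(t,N\sigma)$. Insert (5) into $\Phi_t$, and apply (20) with $S=2(N+3)(N+4)\sigma$. For the upper bound, note that $e^{-x^2/4\sigma+x^2/S}\le e^{-x^2/6\sigma}$. The Gaussian integrals over $x$ give
\[
\Phi_t(\sigma)\ge\Phi_{t-s}(\sigma+s)+\gamma s-O(\sigma^\beta),\qquad
\Phi_t(2\sigma)\le\Phi_{t-s}((N+4)\sigma)+\gamma s+O(\sigma^\beta).
\]
If $s=t$, then (21) follows because $\Phi_0(\sigma)=\frac D2\log2\pi\sigma$. Otherwise $s=N\sigma$. Since $\Phi$ is convex in $1/\sigma$,
\[
\Gamma_t(\sigma)\le\Phi_{t-s}(147\sigma)-\Phi_{t-s}(144\sigma)+O(\sigma^\beta)\le\tfrac{6}{147}\,\Gamma_{t-s}(144\sigma)+O(\sigma^\beta).
\]
The iteration reaches the case $s=t$ after finitely many steps. Since $\frac6{147}\,144^\beta<\frac12$, (21) follows.

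For $1\le s\le t$, apply (20) with $S=8s$ to the numerator and denominator of $\mu_s$. This gives
\[
\log\int e^{y^2/8s}\mu_s(dy)\le\Gamma_{t-s}(s)+O(s^\beta).
\]
By Jensen's inequality and $1+\beta=2/z$,
\[
\int y^2\,\mu_s(dy)=O(s^{2/z}).\tag{22}
\]
In particular, $\ell(t)\le Ct^{1/z}$.

Next let $|x|\ge1$, and suppose $s=2|x|^z\le t$. Use (20) with $S=4s$ to bound $h(0,t)$ from above and $h(x,t)$ from below. Since $(x-y)^2\le2x^2+2y^2$,
\[
h(0,t)-h(x,t)\le\Phi_{t-s}(2s)-\Phi_{t-s}(s/2)+x^2/s+O(s^\beta)=O(|x|^\alpha).
\]
Here we used (21) and $\alpha=z\beta=2-z$. The left side has a symmetric law, so this is the second bound in (3). If $2|x|^z>t$, that bound follows from the first one. This completes (B).

\sub{(c) Matching lower bounds}

Now assume (L) as well. Let $\tau=\min(t,2|x|^z)$, which is at least $2$. By (22), $|\chi_s(k)|\ge1/2$ for $\tau/2\le s\le\tau$ and $|k|\le\kappa:=c\,\tau^{-1/z}$. By (9),
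\[
\E[h(x,t)-h(0,t)]^2\ge c\,\tau\int_{|k|\le\kappa}|e^{ik\cdot x}-1|^2\,|k|^{\theta-D}dk\ge c\,\tau\kappa^\theta\ge c\,\tau^{2\beta}.\tag{23}
\]
For the middle inequality, note that the integral divided by $\kappa^\theta$ is a positive continuous function of $\kappa|x|$. It has a positive limit at infinity, and $\kappa|x|$ is bounded below. The last inequality uses $1-\theta/z=2\beta$.

For $\ell(t)$, take the shear in (11) with $s=t$, and call the resulting height $h^v$. By (9), the linear part of $h^v-h$ carries the factor $e^{ik\cdot vs/t}-1$. For $|v|=t^{1/z}$, the calculation in (23) gives $\|h^v-h\|_2\ge c\,t^\beta$. On the other hand, (11) shows that $\nabla_vh^v$ has the law of $t^{-1}\int y\,\mu_t(dy)$ for every $v$. So $\|h^v-h\|_2\le|v|\,\ell(t)/t$. It follows that $\ell(t)\ge c\,t^{1+\beta-1/z}=c\,t^{1/z}$. Together with (A) and (B), this proves (4a).

Write $Y_t=h(0,t)-\gamma t$. Convexity and (A) give $f_{Y_t}(n)\ge-Ct^\beta+c\,n\,t^{2\beta}$. This is at least $t^\beta$ once $t\ge t_n:=(C_1/n)^{1/\beta}$, for a large constant $C_1$. Every $t\ge t_n$ is a sum of times in $[t_n,2t_n]$. By superadditivity,
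\[
f_{Y_t}(n)\ge c\,t\,n^{1/\beta-1}\quad(t\ge t_n),\qquad\qquad f_{Y_t}(n)\le K\,t\,n^{1/\beta-1}\quad(t>0),\tag{24}
\]
where the second bound comes from (7) and (17). This proves the first part of (4b).

For the tail, take $n=\lambda u^{\beta/(1-\beta)}t^{-\beta}$ with $\lambda$ constant. The restriction $u\le c\,t^{1-\beta}$ ensures $2n\le1$. For small $\lambda$, Markov's inequality and (24) give
\[
\mathbb P(Y_t\ge ut^\beta)\le\exp(-c\,u^{1/(1-\beta)}).
\]
For large $\lambda$ we have $t\ge t_n$ and $f_{Y_t}(n)-n^{-1}\log2\ge ut^\beta$. The Paley-Zygmund inequality for $e^{nY_t}$ then gives
\[
\mathbb P(Y_t\ge ut^\beta)\ge\frac{(\E e^{nY_t})^2}{4\,\E e^{2nY_t}}\ge\exp(-C\,u^{1/(1-\beta)}).
\]
This completes (C).

\sub{(d) Singular covariances}

For general $R$, convolve $\eta$ in space with a smooth even probability density supported in a ball of radius $\varepsilon$. For small $\varepsilon$, the smoothed covariance $R_\varepsilon\ge0$ satisfies (L) with a fixed smaller $a$. It satisfies (U) for $|x|\ge3$ with a fixed larger $A$. This suffices, because (U) was used only at distances at least $2r$, and $r$ is large when $K$ is.

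The constant $q$ is also uniform. Indeed, $\E W_{0,t}(0,0)^2$ is the average of $\exp\int_0^tR_\varepsilon(\sqrt2B_s)\,ds$ over a bridge. Split the time interval in half and use the Cauchy-Schwarz inequality. On each half, the bridge has density at most $2^{D/2}$ with respect to Brownian motion. For Brownian motion from any starting point, the mean of $\int_0^\tau2R_\varepsilon(\sqrt2B_s)\,ds$ is at most $2\int\min(\tau,k^{-2})\hat R(dk)$. This is below $1/2$ for a small $\tau$ independent of $\varepsilon$. Khasminskii's lemma then bounds the exponential moment uniformly.

By dominated convergence in the Wiener chaos expansion, $Z_\varepsilon(x,t)\to Z(x,t)$ in $L^2$. The same holds for the solution with initial datum $y^2$, whose ratio to $Z$ at $x=0$ is $\int y^2\mu_t(dy)$. At fixed $t$, (6) and (8) bound $h_\varepsilon$ in every $L^p$, uniformly in $\varepsilon$. So $Z>0$ and $h_\varepsilon\to h$ in every $L^p$. Under the hypothesis of (B), (3) gives $\gamma_\varepsilon\to\gamma$, and (22) gives uniform integrability of the displacement. Hence (A), (3), (4a) and (24) pass to the limit, and (4b) follows from (24) as before. The theorem is proved.

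\bigskip
We close by comparing with earlier work. For $(D-\theta_0)/2\le\rho<D/2$, the theorem establishes the value $z=(D+4-2\rho)/3$ of [1,3,4], with no loop expansion and no assumption about a fixed point. It also excludes logarithmic corrections. In $D=1$ it gives $\beta=(1+2\rho)/(5-2\rho)$ on this interval. This rules out there the larger values $(1+2\rho)/(3+2\rho)$ of [6] and $1/(3-2\rho)$ of [7]. The same interval closes the gap between $3/(4+\theta)$ and $3/4$ left in [8]. Part (A) improves the variance bound of [8] for every $\theta$ treated there with non-integrable correlations, since $2\beta>1-3\theta/4$.

Condition (U) for one value of $\theta$ implies it for all smaller values. So (B) gives $\Var\,h\le Ct^{1-\epsilon}$, with $\epsilon>0$, for every noise in our class whose correlations decay at least as a power. This includes short-range noise in any dimension, and it is the counterpart for the KPZ equation of the percolation bounds in [20,21].

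We have not reached the expected threshold, which is $\rho=1/4$ in $D=1$. Smallness of $\theta$ was used only to prove (17). In the rest of the range $1/4<\rho<1/2$, that one inequality would imply all of (3) and (4).

\bigskip
{\small\noindent
[1] E. Medina, T. Hwa, M. Kardar and Y.-C. Zhang, Phys. Rev. A {\bf 39}, 3053 (1989).\\{}
[2] M. Kardar, G. Parisi and Y.-C. Zhang, Phys. Rev. Lett. {\bf 56}, 889 (1986).\\{}
[3] J. K. Bhattacharjee and D. Gangopadhyay, arXiv:cond-mat/0509432.\\{}
[4] H. K. Janssen, U. C. T\"auber and E. Frey, Eur. Phys. J. B {\bf 9}, 491 (1999).\\{}
[5] T. Kloss, L. Canet, B. Delamotte and N. Wschebor, Phys. Rev. E {\bf 89}, 022108 (2014).\\{}
[6] Y.-C. Zhang, Phys. Rev. B {\bf 42}, 4897 (1990).\\{}
[7] H. G. E. Hentschel and F. Family, Phys. Rev. Lett. {\bf 66}, 1982 (1991).\\{}
[8] H. Lacoin, Ann. Probab. {\bf 39}, 139 (2011).\\{}
[9] M. Bal\'azs, J. Quastel and T. Sepp\"al\"ainen, J. Amer. Math. Soc. {\bf 24}, 683 (2011).\\{}
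[10] B. Dembin, D. Elboim and R. Peled, arXiv:2504.10379.\\{}
[11] G. Ben Arous and P. Kivimae, arXiv:2605.05631.\\{}
[12] R. C. Dalang, Electron. J. Probab. {\bf 4}, no. 6 (1999).\\{}
[13] U. Schulz, J. Villain, E. Br\'ezin and H. Orland, J. Stat. Phys. {\bf 51}, 1 (1988).\\{}
[14] W.-K. Chen, arXiv:2311.08351.\\{}
[15] A. Auffinger and W.-K. Chen, Commun. Math. Phys. {\bf 335}, 1429 (2015).\\{}
[16] Z. Liu and Z. Xie, arXiv:2609.12820.\\{}
[17] J. Wehr and M. Aizenman, J. Stat. Phys. {\bf 60}, 287 (1990).\\{}
[18] F. Comets and V. Vargas, ALEA {\bf 2}, 267 (2006).\\{}
[19] K. S. Alexander, Ann. Probab. {\bf 25}, 30 (1997).\\{}
[20] R. Basu, V. Sidoravicius and A. Sly, arXiv:2604.01214.\\{}
[21] S. Armstrong and A. Bou-Rabee, arXiv:2610.42124.\par}
\end{document}
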